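\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[hmargin=1.3in,vmargin=1.3in]{geometry}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\hb}{\widehat{\boldsymbol{\beta}}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SQL}{\sqrt{\text{LASSO}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\conv}{conv}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{rem}{Remark}

\begin{document}

\title[The $\SQL$ is nearly minimax for every covariance]{The $\SQL$ is minimax for every covariance matrix, up to a sharp factor $\log\log d$}
\author{Claude}
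\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the out-of-sample prediction error of the $\SQL$ and related estimators when nothing is assumed about sparsity or about the correlations among the $d$ covariates. Our benchmark is the minimax risk over an $\ell_1$-ball for the covariate distribution at hand. For sub-Gaussian data with an arbitrary covariance matrix, we show that the $\SQL$ attains this risk up to a factor $O(\log\log d)$ and an additive term of order $\sigma^2\log(d)/n$. For the constrained LASSO, the same holds in sample for every design matrix. We also construct Gaussian designs on which a factor of order $\log\log d$ is lost for every value of the regularization parameter. The best previous guarantee for all designs that we know of lost a factor $\log d$ and concerned a different estimator.

The results rest on a new inequality, which bounds the local Gaussian width of a convex hull by its local entropy at a single scale. This inequality also gives the sharp form of the ``geometric lemma'' of Milman and Szarek. Our example shows that the conjectured form of that lemma is false.
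\end{abstract}

\section{Introduction}

A predictor is judged by its error on observations that were not used to fit it. Suppose that we have $n$ independent draws of an outcome $Y$ and a vector of covariates $\X\in\R^d$ from a distribution $\P$, with empirical distribution $\P_n$. Write
\[
L(\bb)=\E_{\P}\big[(Y-\X^\top\bb)^2\big],\qquad L_n(\bb)=\E_{\P_n}\big[(Y-\X^\top\bb)^2\big].
\]
We consider the estimators
\begin{equation}\label{eq:est}
\hb_\delta\in\arg\min_{\bb\in\R^d}\ L_n(\bb)^{1/2}+\delta\rho(\bb),
\end{equation}
where $\rho$ is a norm. The choice $\rho=\|\cdot\|_1$ gives the $\SQL$ of \cite{BCW}.

Montiel Olea, Rush, Velez and Wiesel \cite{MRVW} represent \eqref{eq:est} as a distributionally robust optimization problem. They use this representation to bound the out-of-sample error $L(\hb_\delta)$, and to recommend a value of $\delta$, without assuming sparsity. An upper bound of this kind leaves a basic question open. Given the covariates that we actually have, could some other method predict much better? The best achievable error depends heavily on the correlations among the covariates, and the $\ell_1$ penalty takes no account of them.

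This paper answers the question. Let $\bb_0$ minimize $L$, let $\sigma^2=L(\bb_0)$, and suppose that $\|\bb_0\|_1\le R$. Let $\MM$ be the minimax excess prediction error over the $\ell_1$-ball of radius $R$ \emph{for the given distribution of $\X$}; see \eqref{eq:M}. Our main result (Theorem \ref{thm:main}) implies that for sub-Gaussian data and a suitable $\delta$, with high probability,
\begin{equation}\label{eq:intro}
L(\hb_\delta)-L(\bb_0)\le C\Big(\MM\,\log\log d+\frac{\sigma^2\log d}{n}\Big),
\end{equation}
whenever the right-hand side is at most a small multiple of $\sigma^2$. The covariance matrix is arbitrary, and the constant does not depend on it. The additive term is the familiar cost of selecting one covariate out of $d$. The factor $\log\log d$ cannot be improved (Theorem \ref{thm:lower}).

\subsection{Main Contributions}

\subsubsection{Local widths of convex hulls}
The error of a least squares estimator over a convex set $K$ is governed by the Gaussian width of small pieces of $K$. The minimax risk is governed by the local entropy of $K$ at one critical scale. Chaining bounds the width by the entropy at \emph{all} finer scales, about which the minimax risk says nothing. For general convex sets the two quantities can be far apart.

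We show that they are close when $K$ is the symmetric convex hull of $N$ points. If $K$ has local entropy at most $k$ at scale $\eps$, and $k\ge\log N$, then Theorem \ref{thm:hull} gives
\[
w(K\cap tB)\le C\sqrt k\,\big(t+\eps\log\log (16N)\big)\qquad\text{for all }t>0.
\]
Here $w$ is the Gaussian width and $B$ is the Euclidean unit ball. The proof represents a point of $K$ as an average of random vertices and repeatedly doubles the number of vertices. We show that each doubling costs only $C\eps\sqrt k$, and that only about $\log\log N$ doublings have to be paid for.

\subsubsection{Out-of-sample prediction error}
Theorem \ref{thm:main} turns this inequality into an oracle inequality for \eqref{eq:est}. It does not require a linear model for $Y$. It applies to every norm, with $d$ replaced by the number of points needed to generate the unit ball, and so it covers the group and nuclear norms. Theorem \ref{thm:general} treats the constrained estimator under arbitrary covariate distributions and arbitrary fixed designs. Corollary \ref{cor:val} shows that $\delta$ can be selected on a validation sample.

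\subsubsection{Lower bounds}
We build a Gaussian design from the paths of a tree whose branching increases rapidly with depth. On this design the $\SQL$ loses a factor $\log\log d$ even if an oracle chooses $\delta$ after seeing the data. The same tree disproves a conjecture of Milman and Szarek (Corollary \ref{cor:MS}).

\subsection{Related Literature}
Prediction bounds for the LASSO without sparsity go back to \cite{GR}; see also \cite{BMN}. Their rate, $R\sigma\sqrt{\log(d)/n}$ for normalized covariates, is minimax for suitably well-conditioned designs \cite{RWY}. Correlations can make prediction easier. Upper bounds that exploit this appear in \cite{vdGL,DHL}, but they are not matched by lower bounds design by design.

The closest earlier work is that of L.~Zhang \cite{Zhang}. For every fixed design, he constructs an estimator whose in-sample risk over an $\ell_1$-ball is within a factor $O(\log d)$ of the minimax risk. We borrow his idea of first removing a low-dimensional subspace that controls a Kolmogorov width. Neykov \cite{Ney25,Ney26} has recently given efficient estimators that are minimax up to polylogarithmic factors over certain type-2 bodies and over symmetric norm balls.

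The role of local entropy in minimax theory is classical; see \cite{YB}, and \cite{Ney23} for general convex sets. That least squares over a convex set can be far from minimax is shown in \cite{Chat,Zhang}. Other negative results for the LASSO concern the estimation of coefficients \cite{PM} or exactly sparse classes \cite{ZWJ}, and so do not conflict with \eqref{eq:intro}. Our lower bound uses the tension between the noise barrier and the large signal bias described by Bellec \cite{Bellec}.

Milman and Szarek \cite{MS} studied the local width of a convex hull in connection with the duality of entropy numbers. They conjectured a ``geometric lemma'' and proved it up to a power of a logarithm. The Euclidean case of the duality problem was later settled in \cite{AMS}, but to our knowledge the conjecture itself has remained open. Our proofs use Maurey's sampling argument \cite{Pisier}, a mutual information bound of the kind used in \cite{RZ}, and a version of dithered quantization \cite{ZF}. The adaptive truncation that bounds the entropy of our tree follows an idea of Lifshits \cite{Lif}.

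\subsection{Outline}
Section \ref{sec:width} presents the geometric inequalities. Section \ref{sec:risk} gives the bounds on prediction error, Section \ref{sec:delta} discusses the choice of $\delta$, and Section \ref{sec:lower} shows that the bounds are sharp. Appendix \ref{app:proofs} contains the proofs, and Appendix \ref{app:aux} the auxiliary lemmas.

\subsection{Notation}
\emph{Random variables.} The letter $g$ denotes a standard Gaussian vector, and $\|\cdot\|$ is the Euclidean norm. For a random vector $Z$ we write $\|Z\|_{L^2}=(\E\|Z\|^2)^{1/2}$. Shannon entropy and mutual information are denoted by $\Ent$ and $\Inf$. The Gaussian width of a set is $w(T)=\E\sup_{x\in T}\ip gx$. The positive constants $c,C$ may change from line to line, and are absolute unless stated otherwise.

\emph{Convex sets.} A \emph{body} is a nonempty compact convex set $K$ with $K=-K$; it may have empty interior. We say that $K$ is \emph{generated by $N$ points} if there are $x_1,\dots,x_N\in K$ with $K\subset2\conv\{\pm x_1,\dots,\pm x_N\}$. We write $\ell_N=\log\log(16N)\ge1$.

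\emph{Local entropy.} A set is $\eps$-separated if its points are at distances strictly greater than $\eps$ from each other. The local entropy $H_K(\eps)$ is the logarithm of the largest cardinality of an $\eps$-separated subset of $K$ that fits in a ball of radius $2\eps$.

\section{Local widths of convex hulls}\label{sec:width}

Our basic inequality bounds the correlation between a Gaussian vector and a random point of a body.

\begin{thm}\label{thm:core}
Let $K$ be a body with $H_K(1)\le k$, where $k\ge1$. Let $Z$ be a random vector, jointly distributed with $g$, that takes finitely many values in $K$. Put $h=\E[Z\mid g]$. Then
\[
\E\ip gZ\le C\sqrt{\Inf(g;Z)}+C\sqrt k\,\Big(\|h\|_{L^2}+\log\big(2+\|Z-h\|_{L^2}\big)\Big).
\]
\end{thm}

The standard bound is $\E\ip gZ\le\sqrt{2\,\Inf(g;Z)}\,\|Z\|_{L^2}$, which is linear in the fluctuations of $Z$ around $h$. In Theorem \ref{thm:core} these fluctuations enter only through a logarithm. The proof has three steps.
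\begin{itemize}
\item[\textbf{Step 1.}] We add an independent random shift to a point of $K$ and round the sum to a net. The result carries at most $3k$ nats of information about the point, however large the net is.
\item[\textbf{Step 2.}] We apply this rounding to the average of $2^t$ copies of $Z$ that are independent given $g$. Passing from $t$ to $t+1$ lowers the correlation of the rounded average with $g$ by at most $C\sqrt k$.
\item[\textbf{Step 3.}] After logarithmically many doublings the average is close to $h$, and the remaining correlation can be bounded directly.
\end{itemize}

For a convex hull, we take $Z$ to be an average of about $k/\log N$ random vertices. Once a subspace of dimension $Ck$ is removed, this average fluctuates by at most $C\sqrt{\log N}$. The logarithm in Theorem \ref{thm:core} then becomes $\log\log N$.

\begin{thm}\label{thm:hull}
Let $K$ be a body generated by $N$ points, and suppose that $H_K(\eps)\le k$ for some $\eps>0$ and $k\ge1$. Then every measurable function $h$ with values in $K$ satisfies
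\[
\E\ip g{h(g)}\le C\sqrt k\,\|h(g)\|_{L^2}+C\eps\Big(\ell_N\sqrt k+\sqrt{\log(16N)}\Big).
\]
In particular, $w(K\cap tB)$ obeys the same bound with $t$ in place of $\|h(g)\|_{L^2}$.
\end{thm}

Suppose that a set $S$ has at most $e^k$ points and that $K=\conv S$ can be covered by $e^k$ unit balls. The conjecture of \cite{MS}, in its mean width form, states that $w(K\cap B)\le C\sqrt k$. The correct bound has exactly one additional logarithm.

\begin{corollary}\label{cor:MS}
Let $k\ge1$ and $r\ge2$. Let $S=-S\subset rB$ have at most $e^k$ points, and suppose that $K=\conv S$ is covered by $e^k$ unit balls. Then
\[
w(K\cap B)\le C\sqrt k\,\log r.
\]
For arbitrarily large $r$ there are $k$ and $S$ that satisfy these hypotheses and have $w(K\cap B)\ge c\sqrt k\log r$. In particular, the conjecture is false.
\end{corollary}

\section{Finite sample guarantees for the prediction error}\label{sec:risk}

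Assume that $(\X,Y)$ has finite second moments. Let $\Sigma=\E[\X\X^\top]$, which may be singular, and let $\|v\|_\Sigma=\|\Sigma^{1/2}v\|$. Let $\bb_0$ minimize $L$ and assume that $\sigma^2=L(\bb_0)>0$. Then
\[
L(\bb)-L(\bb_0)=\|\bb-\bb_0\|_\Sigma^2.
\]
For $R>0$ our benchmark is
\begin{equation}\label{eq:M}
\MM=\frac{\sigma^2}n+\inf_{\widehat f}\ \sup_{\rho(\bb)\le R}\ \E_{\bb}\big[(\widehat f(\X)-\X^\top\bb)^2\big].
\end{equation}
Under $\E_{\bb}$, the predictor $\widehat f$ is fitted on $n$ observations from the model $Y=\X^\top\bb+\sigma\xi$ and evaluated at a new draw of $\X$. The covariates have the same distribution as under $\P$, and $\xi$ is an independent standard Gaussian. The infimum is over all predictors. They may be nonlinear, and they may use $R$, $\sigma$ and the distribution of $\X$. The term $\sigma^2/n$ is included for convenience. It changes the order of $\MM$ only when the ball has $\|\cdot\|_\Sigma$-diameter below $\sigma/\sqrt n$.

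Suppose that the unit ball of $\rho$ is generated by $N$ points. For the $\ell_1$-norm we can take $N=d$. Standard nets give $N\le G\,5^m$ for the group norm with $G$ groups of size $m$, and $N\le9^{p+q}$ for the nuclear norm on $p\times q$ matrices. Define
\begin{equation}\label{eq:E}
\EE=\ell_N\,\MM+\Big(\MM\cdot\frac{\sigma^2\log(16N)}n\Big)^{1/2}.
\end{equation}
Then $\EE\le2\ell_N\MM+\sigma^2\log(16N)/n$, which is the form used in \eqref{eq:intro}. Also $\EE\le C\MM\sqrt{\log(16N)}$, since $\MM\ge\sigma^2/n$.

\subsection{The sub-Gaussian case}
Assume that, for some constant $\kappa$,
\begin{equation}\label{eq:sg}
\|aY+\X^\top v\|_{\psi_2}\le\kappa\,\|aY+\X^\top v\|_{L^2}\qquad\text{for all }a\in\R,\ v\in\R^d,
\end{equation}
where $\|\cdot\|_{\psi_2}$ is the sub-Gaussian norm. Every centered Gaussian distribution satisfies \eqref{eq:sg} with $\kappa=2$, whatever its covariance. The condition does not require $\E[Y\mid\X]$ to be linear.

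\begin{thm}\label{thm:main}
Assume \eqref{eq:sg}. There are constants $c,C,C_0$, depending only on $\kappa$, with the following property. Let $R>0$ and $\alpha\in(0,1)$ satisfy $\EE+\sigma^2\log(e/\alpha)/n\le c\sigma^2$, and put
\begin{equation}\label{eq:delta}
\delta_*=\frac{C_0\,\EE}{\sigma R}.
\end{equation}
For each $\delta\in[\delta_*,2\delta_*]$, with probability at least $1-\alpha$, every solution of \eqref{eq:est} satisfies
\begin{equation}\label{eq:main}
L(\hb_\delta)-L(\bb_0)\le C\Big(\min_{\rho(\bb)\le R}\|\bb-\bb_0\|_\Sigma^2+\EE+\frac{\sigma^2\log(e/\alpha)}n\Big).
\end{equation}
If $\rho(\bb_0)\le R$, then on the same event $\rho(\hb_\delta)\le CR\log(e/\alpha)$.
\end{thm}

\begin{rem}[Testing distributions]\upshape
Let $\widehat{\mathcal W}$ be the $\rho$-max-sliced Wasserstein metric of \cite{MRVW}, with exponent $2$ and hyperparameter $1$. If $L_{\Q}$ denotes the prediction error under a distribution $\Q$, that paper shows that
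\begin{equation}\label{eq:lip}
\big|L_{\Q}(\bb)^{1/2}-L(\bb)^{1/2}\big|\le(1+\rho(\bb))\,\widehat{\mathcal W}(\P,\Q).
\end{equation}
Theorem \ref{thm:main} controls both $L(\hb_\delta)$ and $\rho(\hb_\delta)$. It therefore bounds the error at every testing distribution close to $\P$.
\end{rem}

\subsection{The general case}
We now allow any distribution of the covariates. Let $\|v\|_n^2=\E_{\P_n}[(\X^\top v)^2]$, and let $\Delta\ge0$ be the smallest number such that
\begin{equation}\label{eq:Delta}
\tfrac12\|v\|_\Sigma-\Delta\rho(v)\le\|v\|_n\le2\|v\|_\Sigma+\Delta\rho(v)\qquad\text{for all }v\in\R^d.
\end{equation}
Taking $\bb=tv$ in \eqref{eq:lip} and letting $t\to\infty$ shows that $\Delta\le\widehat{\mathcal W}(\P,\P_n)$.

\begin{thm}\label{thm:general}
Suppose that $Y=\X^\top\bb_0+\sigma\xi$, where $\xi$ is an independent standard Gaussian and $\rho(\bb_0)\le R$. Let $\widetilde\bb$ minimize $L_n$ subject to $\rho(\bb)\le R$. Then
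\[
\E\|\widetilde\bb-\bb_0\|_\Sigma^2\le C\,\EE\,\Big(1+\frac{R^2\,\E[\Delta^2]}{\MM}\Big).
\]
If the design is deterministic and $\Sigma$ is its Gram matrix divided by $n$, so that \eqref{eq:M} refers to in-sample error, then $\E\|\widetilde\bb-\bb_0\|_\Sigma^2\le C\,\EE$.
\end{thm}

The last statement holds for every design matrix, radius and noise level. It is the one to compare with the factor $\log d$ in \cite{Zhang}.

\section{Recommendation to select the regularization parameter}\label{sec:delta}

The oracle value \eqref{eq:delta} is proportional to the target excess error divided by $\sigma R$. If $\MM$ has its worst-case order $R\sigma\sqrt{\log(d)/n}$ and exceeds $\sigma^2\log(d)/n$, then $\delta_*$ is the choice of \cite{BCW}, of order $\sqrt{\log(d)/n}$, times $\log\log d$. When correlations make prediction easier, $\delta_*$ decreases with $\MM$. The oracle value need not be known.

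\begin{corollary}\label{cor:val}
In the setting of Theorem \ref{thm:main}, let $\mathcal D$ be a finite grid that meets $[\delta_*,2\delta_*]$, with $\log(2|\mathcal D|/\alpha)\le cn$. Choose $\widehat\delta\in\mathcal D$ by minimizing the squared error of $\hb_\delta$ on an independent sample of size $n$. With probability at least $1-2\alpha$, the estimator $\hb_{\widehat\delta}$ satisfies \eqref{eq:main} with $\log(e/\alpha)$ replaced by $\log(e|\mathcal D|/\alpha)$.
\end{corollary}

Under the hypotheses of Theorem \ref{thm:main}, $\delta_*$ lies between constant multiples of $\sigma/(nR)$ and $\sigma/R$. Hence one dyadic grid with $O(\log n)$ points serves for all covariance matrices and for all ratios $R/\sigma$ between two fixed powers of $n$. The resulting procedure uses no knowledge of $\Sigma$, $\sigma$ or $R$.

\section{Lower bounds}\label{sec:lower}

Both terms of \eqref{eq:E} are needed, however the regularization parameter is chosen.

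\begin{thm}\label{thm:lower}
Let $\rho=\|\cdot\|_1$, let $d$ be sufficiently large, and let $n=\lfloor\sqrt d\rfloor$. For each of the following two inequalities there are a centered Gaussian distribution of $(\X,Y)$ and a radius $R\ge\|\bb_0\|_1$ such that, with probability at least $0.9$, the inequality holds for all $\delta\ge0$ and all solutions of \eqref{eq:est}:
\begin{align}
L(\hb_\delta)-L(\bb_0)&\ge c\Big(\MM+\frac{\sigma^2\log d}n\Big)\log\log d,\tag{a}\\
L(\hb_\delta)-L(\bb_0)&\ge c\,\MM\sqrt{\log d}.\tag{b}
\end{align}
In \textup{(a)}, all covariates have the same variance.
\end{thm}

The proof uses only the optimality conditions, so it applies also to the penalized and constrained forms of the ordinary LASSO. Both examples satisfy $\EE=o(\sigma^2)$, so Theorem \ref{thm:main} applies to them. The worst-case ratio of the error of the best-tuned $\SQL$ to $\MM+\sigma^2\log(d)/n$ is thus of order exactly $\log\log d$. We do not know whether some other polynomial-time method attains $\MM$ within a constant factor for every design.

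\appendix

\section{Proof of Results in the Main Text}\label{app:proofs}

\subsection{Proof of Theorem \ref{thm:core}}

\textbf{Step 1.} Let $\mathcal N$ be a maximal $4$-separated subset of $2K$. Let $q\colon2K\to\mathcal N$ be a nearest point map, so that $\|q(x)-x\|\le4$. Let $\mathcal U$ be a maximal $8$-separated subset of $K$.

The balls of radius $16$ centered at the points of $2\,\mathcal U$ cover $2K$. Since $H_{2K}(2)\le k$, Lemma \ref{lem:entropy} shows that each of them contains at most $e^{3k}$ points of $\mathcal N$. Therefore
\[
\log|\mathcal N|-\log|\mathcal U|\le3k.
\]
For each $z\in K$, the map $u\mapsto q(z+u)$ is injective on $\mathcal U$. Now let $W$ be a random point of $K$, let $F$ be any random variable, and let $U$ be uniform on $\mathcal U$ and independent of $(g,W,F)$. Then $Q=q(W+U)$ satisfies
\begin{equation}\label{eq:dither}
\Inf(g;Q\mid F)\le\Ent(Q)-\Ent(Q\mid g,W,F)\le\log|\mathcal N|-\log|\mathcal U|\le3k.
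\end{equation}

\textbf{Step 2.} Let $W_t$ be the average of $2^t$ vectors that, given $g$, are independent and have the conditional distribution of $Z$. Then $W_t\in K$. Define
\[
w_t=\E\ip g{q(W_t+U)},
\]
where $U$ is uniform on $\mathcal U$ and independent of everything else. We claim that
\begin{equation}\label{eq:double}
w_t-w_{t+1}\le C\sqrt k.
\end{equation}
Write $W_{t+1}=(W'+W'')/2$, where both $(g,W')$ and $(g,W'')$ have the distribution of $(g,W_t)$. Take three independent shifts $U,U',U''$ and set
\[
Q'=q(W'+U'),\qquad Q''=q(W''+U''),\qquad Q=q(W_{t+1}+U).
\]
Define
\[
A=\tfrac12(Q'+Q'')-Q,\qquad V=\tfrac12(U'+U'')-U.
\]
Then $w_t-w_{t+1}=\E\ip gA$. We have $A\in4K$ and $\|A-V\|\le8$, and $V$ is independent of $g$. The chain rule and three applications of \eqref{eq:dither} give
\[
\Inf(g;A)\le\Inf(g;Q')+\Inf(g;Q''\mid Q')+\Inf(g;Q\mid Q',Q'')\le9k.
\]
Since $H_{4K}(8)\le k$, Lemma \ref{lem:compare} yields \eqref{eq:double}.

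\textbf{Step 3.} The rounding error $Z+U-q(Z+U)$ has norm at most $4$. It is a function of $(Z,U)$, and $\Inf(g;Z,U)=\Inf(g;Z)$. As $\E\ip gU=0$, Lemma \ref{lem:info} gives
\[
\E\ip gZ-w_0\le4\sqrt{2\,\Inf(g;Z)}.
\]
Let $J\ge0$ be the smallest integer with $2^J\ge\|Z-h\|_{L^2}^2$. By conditional independence,
\[
\|W_J\|_{L^2}^2=\|h\|_{L^2}^2+2^{-J}\|Z-h\|_{L^2}^2\le\|h\|_{L^2}^2+1.
\]
Apply Lemma \ref{lem:compare} in the body $2K$, with $A=q(W_J+U)$, $V=U$ and $r=\|h\|_{L^2}+5$. Together with \eqref{eq:dither}, it gives $w_J\le C\sqrt k\,(\|h\|_{L^2}+1)$. Summing \eqref{eq:double} over $0\le t<J$ completes the proof, because $J\le C\log(2+\|Z-h\|_{L^2})$. \qed

\subsection{Proof of Theorem \ref{thm:hull}}
By scaling, assume that $\eps=1$. After replacing $h$ by $h/2$ and $K$ by a subset, we may also assume that $K=\conv\{\pm x_1,\dots,\pm x_N\}$. Let $\Pi$ be the projection from Lemma \ref{lem:proj}. Its kernel has dimension at most $Ck$, so by the Cauchy--Schwarz inequality
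\[
\E\ip gh\le C\sqrt k\,\|h\|_{L^2}+\E\ip g{\Pi h}.
\]
Write $h(g)$ as a convex combination of the $2N$ points $\pm x_j$. Choosing the weight vector of smallest Euclidean norm makes this representation measurable. Given $g$, draw $s=\lceil k/\log(2N)\rceil$ of these points independently according to the weights. Let $Z$ be the average of their images under $\Pi$. Then $\E[Z\mid g]=\Pi h$ and
\[
\Inf(g;Z)\le s\log(2N)\le k+\log(2N).
\]
Since $\Pi K\subset C\sqrt k\,B$, we also have
\[
\|Z-\Pi h\|_{L^2}\le C\sqrt{k/s}\le C\sqrt{\log(2N)}.
\]
Finally, $H_{\Pi K}(16)\le Ck$. Theorem \ref{thm:core}, applied to $Z/16$ in the body $\Pi K/16$, gives
\[
\E\ip g{\Pi h}=\E\ip gZ\le C\sqrt{k+\log(2N)}+C\sqrt k\,\big(\|h\|_{L^2}+\ell_N\big).
\]
This proves the first claim. For the second, let $h(g)$ be a measurable maximizer of $\ip g\cdot$ over $K\cap tB$. \qed

\subsection{Proof of Corollary \ref{cor:MS}}
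The covering assumption gives $H_K(2)\le k$. Let $h(g)$ maximize $\ip g\cdot$ over $K\cap B$, and draw $Z\in S$ so that $\E[Z\mid g]=h(g)$. Then $\Inf(g;Z)\le k$ and $\|Z-h\|_{L^2}\le r$. Theorem \ref{thm:core}, applied in $K/2$, gives the upper bound.

For the lower bound, take the points $\pm x_v$ of Lemma \ref{lem:tree} and divide them by the covering radius in part (i) of that lemma, which we may assume is at least $1$. The hypotheses then hold with $r=2^J$ and $k=CJ4^J$. By part (ii), the width is at least $cJ\sqrt k$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Constants in this proof may depend on $\kappa$. Let $K=\{\Sigma^{1/2}v:\rho(v)\le1\}$, a body generated by $N$ points. Put $\eps^2=200\MM$ and $k=n\eps^2/\sigma^2$. Lemma \ref{lem:fano} gives $H_K(\eps/R)\le k$. By Theorem \ref{thm:hull} and \eqref{eq:E},
\begin{equation}\label{eq:ab}
w(K\cap tB)\le at+b_0\quad\text{for all }t>0,\qquad a=C\sqrt k,\qquad b_0=\frac{C\sqrt n\,\EE}{\sigma R}.
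\end{equation}

\textbf{Step 1.} Let $\gamma=C_1/\sqrt n$, where $C_1$ is fixed below, and let $b=\delta/(2\gamma)$. We take $C_0$ large enough that $b\ge b_0$. Set
\[
u=\sqrt{\log(2/\alpha)},\qquad\omega=a+u,\qquad\nu(v)=b\rho(v)+\omega\|v\|_\Sigma.
\]
The set $T=\{\Sigma^{1/2}v:\nu(v)\le1\}$ lies in $b^{-1}(K\cap(b/\omega)B)$. Thus $w(T)\le2$ by \eqref{eq:ab}, and $u\operatorname{diam}(T)\le2$.

Let $\bb_1$ attain the minimum in \eqref{eq:main}, and write $G(\bb)=L_n(\bb)^{1/2}-L(\bb)^{1/2}$. By Lemma \ref{lem:dev}, we can choose $C_1$ so that, for each fixed $z>0$, with probability at least $1-\alpha$,
\begin{equation}\label{eq:event}
|G(\bb_1+v)-G(\bb_1)|\le\gamma z\qquad\text{whenever }\nu(v)\le z.
\end{equation}

\textbf{Step 2.} Let $\phi$ be as in Lemma \ref{lem:phi}, so that $L(\bb)^{1/2}=\sigma+\phi(\|\bb-\bb_0\|_\Sigma)$. Let $\eta=2\gamma\omega$. Then
\[
\sigma^2\eta^2\le C\Big(\MM+\frac{\sigma^2\log(e/\alpha)}n\Big).
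\]
If $c$ is small enough, it follows that $\eta\le1/4$ and $\delta R\le\sigma$. Define
\[
r_1=\|\bb_1-\bb_0\|_\Sigma,\qquad s=r_1+8\eta\sigma+2\sqrt{\sigma\delta R}+2\delta R.
\]
Then $\phi(s)\ge s^2/(2\sigma+s)\ge\delta R$. We work on the event \eqref{eq:event} with $z=5\phi(s)/\gamma$.

Let $F(v)$ be the objective in \eqref{eq:est} at $\bb_1+v$ minus its value at $\bb_1$, and write $r=\|\bb_1+v-\bb_0\|_\Sigma$. The change in the penalty is at least
\[
\delta\rho(v)-2\delta R=2\gamma\nu(v)-\eta\|v\|_\Sigma-2\delta R,
\]
and $\|v\|_\Sigma\le r+r_1$. Hence, for $\nu(v)\le z$, Lemma \ref{lem:phi} gives
\begin{align*}
F(v)&\ge\big(\phi(r)-\eta r\big)-\big(\phi(r_1)+\eta r_1\big)-2\delta R-\gamma z+2\gamma\nu(v)\\
&\ge\tfrac12\phi(r)-9\phi(s)+2\gamma\nu(v).
\end{align*}
If $\nu(v)=z$, the right-hand side is at least $\phi(s)>0$. Since $F$ is convex and $F(0)=0$, every minimizer $\widehat v$ of $F$ has $\nu(\widehat v)<z$. At $\widehat v$ the display therefore gives $\phi(r)\le18\phi(s)$. As $\phi$ is convex and $\phi(0)=0$, this implies $r\le18s$. Since $\delta^2R^2\le\sigma\delta R\le2C_0\EE$, the bound \eqref{eq:main} follows.

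If $\rho(\bb_0)\le R$, then $r_1=0$ and $s^2\le C\EE\log(e/\alpha)$. Moreover,
\[
\delta\rho(\widehat v)\le2\gamma z=10\phi(s)\le5s^2/\sigma.
\]
By \eqref{eq:delta}, this gives $\rho(\widehat v)\le CR\log(e/\alpha)$, and the last claim follows. \qed

\subsection{Proof of Theorem \ref{thm:general}}
Let $\eps$ and $k$ be as in the previous proof. Condition on the design matrix $\mathbb X$, and put
\[
K_n=\{\mathbb Xv/\sqrt n:\rho(v)\le R\},\qquad\eps'=\eps+R\Delta.
\]
Consider a $6\eps'$-separated subset of $K_n$ inside a ball of radius $12\eps'$, and choose preimages $v_i$ with $\rho(v_i)\le R$. By \eqref{eq:Delta},
\[
2\eps'<\|v_i-v_j\|_\Sigma\le52\eps'\qquad\text{for }i\ne j.
\]
Lemmas \ref{lem:fano} and \ref{lem:entropy} show that there are at most $e^{6k}$ such points. Thus $H_{K_n}(6\eps')\le6k$.

Let $g\in\R^n$ collect the noise variables, let $\tau=\sigma/\sqrt n$, and let $h=\mathbb X(\widetilde\bb-\bb_0)/\sqrt n$. Then $h/2\in K_n$. The fitted values are the projection of the outcomes onto a convex set, so $\|h\|^2\le\tau\ip gh$. Write $x^2=\E[\|h\|^2\mid\mathbb X]$. Theorem \ref{thm:hull} and the identity $\tau\sqrt k=\eps$ give
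\[
x^2\le C\eps x+C\eps'\Big(\eps\,\ell_N+\tau\sqrt{\log(16N)}\Big).
\]
Hence $x^2\le C\EE(1+R\Delta/\sqrt{\MM})$. For a deterministic design $\Delta=0$, and this is the claim. In general, \eqref{eq:Delta} gives $\|\widetilde\bb-\bb_0\|_\Sigma\le2\|h\|+4R\Delta$. Squaring, taking expectations and using $\EE\ge\MM$ completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:val}}
Apply Theorem \ref{thm:main} to a point of $\mathcal D\cap[\delta_*,2\delta_*]$. Then condition on the training sample and apply Lemma \ref{lem:select} to the validation sample. \qed

\subsection{Proof of Theorem \ref{thm:lower}}

\textbf{Step 1: a common framework.} Let $x_1,\dots,x_p\in\R^{D_1}$ and $T=\conv\{\pm x_j\}$. Add $s$ further coordinates, and use a prime to denote components in them. Let $D=D_1+s\le n/100$. Let $A$ be the $D\times d$ matrix whose columns are the vectors $x_j$ and the $s$ vectors $\Lambda e'_l$, where $\Lambda\ge1$. We repeat $x_1$ as often as needed to reach $d$ columns.

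Set $\X=A^\top W$ with $W\sim N(0,I_D)$, and $Y=\X^\top\bb_0+\sigma\xi$ with an independent standard Gaussian $\xi$. The vector $\bb_0$ has entries $1/s$ on the columns $\Lambda e'_l$ and zeros elsewhere, and $R=1$. Write $\theta_0=A\bb_0$ and $\widehat\theta=A\hb_\delta$. Then
\[
\|\theta_0\|^2=\Lambda^2/s,\qquad L(\hb_\delta)-L(\bb_0)=\|\widehat\theta-\theta_0\|^2.
\]
Let $\Gamma$ be the $n\times D$ matrix with rows $W_i^\top$, and let $\boldsymbol\xi$ be the noise vector. Put $\widehat S=\Gamma^\top\Gamma/n$ and $z=\sigma\Gamma^\top\boldsymbol\xi/n$. We claim that if
\begin{equation}\label{eq:bad}
\|\widehat S\|_{\rm op}\le2,\qquad\|z'\|\le\|\theta_0\|,\qquad\sup_{h\in T\cap B}\ip zh>6\|\theta_0\|^2+\|\theta_0\|,
\end{equation}
then $\|\widehat\theta-\theta_0\|>\|\theta_0\|/2$ for every $\delta\ge0$ and every solution.

Since $n>D$, almost surely $L_n$ has no zero. Put $\lambda=\delta L_n(\hb_\delta)^{1/2}$ and $r=z-\widehat S(\widehat\theta-\theta_0)$. The optimality conditions for \eqref{eq:est} state that each column $A_j$ satisfies
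\[
|\ip r{A_j}|\le\lambda,\qquad\widehat\beta_j\ip r{A_j}=\lambda|\widehat\beta_j|.
\]
Suppose that $\|\widehat\theta-\theta_0\|\le\|\theta_0\|/2$. Then $\|r-z\|\le\|\theta_0\|$, so the first condition and \eqref{eq:bad} give $\lambda>6\|\theta_0\|^2$. On the other hand,
\[
\|\theta_0\|^2\sum_{l\le s}\widehat\beta'_l=\ip{\widehat\theta}{\theta_0}\ge\tfrac12\|\theta_0\|^2.
\]
Summing the second condition over the $s$ added columns gives
\[
\frac\lambda2\le\ip{r'}{\widehat\theta'}\le2\|\theta_0\|\cdot\frac32\|\theta_0\|.
\]
This is a contradiction, and the claim follows.

The first condition in \eqref{eq:bad} holds with probability tending to one, by the standard bound on the norm of a Gaussian matrix. For the other two, note that $z=(\sigma/\sqrt n)(\|\boldsymbol\xi\|/\sqrt n)\,g$ with $g$ standard Gaussian.

\textbf{Step 2: part (a).} Take the vectors $x_v$ of Lemma \ref{lem:tree}, with $k=J4^J$. Let $\Lambda$ be their common norm and let $\sigma^2=n/k$. By part (ii) of that lemma and Gaussian concentration, there is an absolute constant $c_1>0$ such that
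\[
\sup_{h\in T\cap B}\ip zh\ge c_1J
\]
with probability tending to one as $J\to\infty$. Let $s=\lceil7\Lambda^2/(c_1J)\rceil$. For large $J$ we have $s\le k$ and $c_1J/14\le\|\theta_0\|^2\le c_1J/7$.

Choose the largest $J$ for which $D\le n/100$. Since $2^k\le D\le e^{Ck}$, we have $ck\le\log d\le Ck$ and $J\ge c\log\log d$. As $\E\|z'\|^2=s/k\le1$, all of \eqref{eq:bad} holds with probability tending to one. The excess error is then at least $cJ$.

It remains to bound $\MM$. The image under $A$ of the unit $\ell_1$-ball lies in the sum of $T$ and an $s$-dimensional ball of radius $\Lambda$. By Lemma \ref{lem:tree}(i) and the bound $s\log(3\Lambda)\le Ck$, this image has a $C$-net of at most $e^{Ck}$ of its own points. Apply Lemma \ref{lem:select} to this net with $\alpha=e^{-k}$. With probability at least $1-e^{-k}$, least squares over the net has excess error at most $C(1+\sigma^2k/n)\le C$. Its excess error never exceeds $4\Lambda^2\le4^{J+1}$. Therefore $\MM\le C$. Since $\sigma^2\log(d)/n\le C$ as well, part (a) follows.

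\textbf{Step 3: part (b).} Let $s=1$, $D=\lfloor n/100\rfloor$ and $\sigma^2=n$, and let the $x_j$ be the standard basis of $\R^{D_1}$. With probability tending to one, the supremum in \eqref{eq:bad} is at least $c_1\sqrt{\log d}$ for an absolute constant $c_1>0$. Take $\Lambda^2=c_1\sqrt{\log d}/7$. Then \eqref{eq:bad} holds with probability tending to one, and the excess error is at least $c\sqrt{\log d}$.

To bound $\MM$, estimate the first $D_1$ coordinates of $A\bb$ by zero and the last one by $n^{-1}\sum_iW'_iY_i$. For $\|\bb\|_1\le1$, the risk of this estimator is at most $1+3(\sigma^2+\Lambda^2)/n\le C$. Thus $\MM\le C$, and part (b) follows. \qed

\section{Auxiliary Results}\label{app:aux}

\begin{lemma}\label{lem:entropy}
Let $K$ be a body. Then $H_K(\eps)$ is nonincreasing in $\eps$, nondecreasing in $K$, and equal to $H_{\lambda K}(\lambda\eps)$ for $\lambda>0$. Suppose that $H_K(\eps)\le k$, and let $j\ge0$ be an integer. Then the intersection of $K$ with a ball of radius $2^j\eps$ is covered by $e^{jk}$ balls of radius $\eps$. In particular, it contains at most $e^{jk}$ points of any $2\eps$-separated set.
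\end{lemma}

\begin{proof}
Monotonicity in $K$ and the scaling identity are clear. Together with $\lambda K\subset K$ for $\lambda\le1$, they give monotonicity in $\eps$. A maximal separated set is a net. Hence, for every $\eps'\ge\eps$, the intersection of $K$ with a ball of radius $2\eps'$ is covered by $e^k$ balls of radius $\eps'$. Apply this $j$ times.
\end{proof}

\begin{lemma}\label{lem:info}
For any square integrable random vector $Z$, we have $\E\ip gZ\le\sqrt{2\,\Inf(g;Z)}\,\|Z\|_{L^2}$.
\end{lemma}

\begin{proof}
A distribution with mean $m$ has Kullback--Leibler divergence at least $\|m\|^2/2$ from the standard Gaussian. Applying this to the conditional distribution of $g$ given $Z$ gives $\E\|\E[g\mid Z]\|^2\le2\,\Inf(g;Z)$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

The next lemma is what allows us to use a fresh shift at each doubling. The vector $A$ in it may be very large.

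\begin{lemma}\label{lem:compare}
Let $K$ be a body with $H_K(r)\le k$, where $k\ge1$. Let $A$ be a random point of $K$. Suppose that $V$ is independent of $g$ and that $\|A-V\|_{L^2}\le r$. Then
\[
\E\ip gA\le Cr\big(\sqrt{\Inf(g;A)}+\sqrt k\big).
\]
\end{lemma}

\begin{proof}
Let $A^\circ$ be the point nearest to $A$ in a maximal $2r$-separated subset of $K$. Then $\|A-A^\circ\|\le2r$ and $\|A^\circ-V\|_{L^2}\le3r$. Since $\E\ip gV=0$,
\[
\E\ip gA=\E\ip g{A-A^\circ}+\E\ip g{A^\circ-V}.
\]
The vector $A-A^\circ$ is a function of $A$. By Lemma \ref{lem:info}, the first term is at most $2r\sqrt{2\,\Inf(g;A)}$.

For the second term, let $j\ge0$ be the smallest integer with $\|A^\circ-V\|\le2^jr$. Then $j\le\|A^\circ-V\|/r$, so $\E j\le3$. A nonnegative integer variable has entropy at most $1+\log(1+\E j)$, so $\Ent(j)\le3$. Given $V$ and $j$, Lemma \ref{lem:entropy} leaves at most $e^{jk}$ possible values for $A^\circ$. Using the independence of $g$ and $V$, we get
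\[
\Inf(g;A^\circ-V)\le\Inf(g;A^\circ\mid V)\le\Ent(A^\circ\mid V)\le3+3k.
\]
By Lemma \ref{lem:info}, the second term is at most $3r\sqrt{12k}$.
\end{proof}

\begin{lemma}\label{lem:proj}
Let $K$ be a body with $H_K(1)\le k$, where $k\ge1$. There is an orthogonal projection $\Pi$, whose kernel has dimension at most $Ck$, such that $\Pi K\subset C\sqrt k\,B$ and $H_{\Pi K}(16)\le Ck$.
\end{lemma}

\begin{proof}
Let $m=2\lceil2k\rceil$. If the span of $K$ has dimension less than $m$, take it as the kernel. Otherwise, choose $y_1,\dots,y_m\in K$ to maximize the determinant of their Gram matrix $\mathsf G$. Let $r_i$ be the distance from $y_i$ to the span of the others, and assume that $r_1$ is the smallest of these distances. Let $\Pi$ have kernel $\operatorname{span}(y_2,\dots,y_m)$. Maximality gives $\Pi K\subset r_1B$.

Since $(\mathsf G^{-1})_{ii}=r_i^{-2}\le r_1^{-2}$, at least $m/2$ eigenvalues of $\mathsf G$ are at least $r_1^2/2$. The body $K$ contains the ellipsoid $\{\sum a_iy_i:\|a\|\le m^{-1/2}\}$. It therefore contains a ball of dimension $m/2$ and radius $r_1/\sqrt{2m}$. By volume, a ball of that dimension and of radius $2$ contains a $1$-separated set of at least $2^{m/2}>e^k$ points. Hence $r_1<2\sqrt{2m}\le C\sqrt k$.

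To bound the entropy of $\Pi K$, let $K'=\{x\in K:\|\Pi x\|\le32\}$. The body $F=(I-\Pi)K'$ has dimension less than $m$. By volume, it is covered by at most $65^m$ sets of the form $(I-\Pi)x_i+F/32$, with $x_i\in K'$. So for each $x\in K'$ there are an index $i$ and a point $x'\in K'$ such that
\[
y=x-x_i-x'/32\quad\text{satisfies}\quad y=\Pi y.
\]
Then $y\in3(K\cap32B)$ and $\|\Pi x-\Pi x_i-y\|\le1$. By Lemma \ref{lem:entropy}, $K\cap32B$ is covered by $e^{5k}$ unit balls. It follows that $\Pi K\cap32B=\Pi K'$ is covered by $65^me^{5k}$ balls of radius $4$.

Finally, take a $16$-separated subset of $\Pi K$ inside a ball of radius $32$. Subtracting one of its points and dividing by $2$ gives an $8$-separated subset of $\Pi K\cap32B$. Thus $H_{\Pi K}(16)\le m\log65+5k$.
\end{proof}

\begin{lemma}\label{lem:fano}
Let $K_R=\{\Sigma^{1/2}v:\rho(v)\le R\}$, $\eps^2=200\MM$ and $k=n\eps^2/\sigma^2$. Then $k\ge200$ and $H_{K_R}(\eps)\le k$. This holds for random and for deterministic designs.
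\end{lemma}

\begin{proof}
The first claim follows from $\MM\ge\sigma^2/n$. If the second fails, then $H_{K_R}(\eps/4)>k$. So there are more than $e^k$ admissible coefficient vectors that are $\eps/4$-separated in $\|\cdot\|_\Sigma$ and lie within $\eps/2$ of a common center. The divergence between the distributions of the sample under $\bb$ and $\bb'$ is $n\|\bb-\bb'\|_\Sigma^2/(2\sigma^2)$. Under the uniform prior on these vectors, the mutual information between the parameter and the sample is therefore at most $k/8$. By Fano's inequality, every predictor has $L^2$ error greater than $\eps/8$ with probability at least $1/2$. Hence $\MM\ge\eps^2/128$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:dev}
Assume \eqref{eq:sg}, and let $G(\bb)=L_n(\bb)^{1/2}-L(\bb)^{1/2}$. Let $S\subset\R^d$ be bounded, let $T=\Sigma^{1/2}S$, and let $u\ge0$. With probability at least $1-2e^{-u^2}$,
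\[
\sup_{\bb,\bb'\in S}|G(\bb)-G(\bb')|\le\frac{C\kappa^2}{\sqrt n}\big(w(T)+u\operatorname{diam}(T)\big).
\]
\end{lemma}

\begin{proof}
We use two published results. First, suppose that a matrix $M$ has $n$ independent isotropic rows with sub-Gaussian norm at most $\kappa$. By \cite[Theorem 1.3]{LMPV}, the process $Z_x=\|Mx\|-\sqrt n\|x\|$ satisfies $\|Z_x-Z_y\|_{\psi_2}\le C\kappa^2\|x-y\|$. Second, suppose that a process on $T$ satisfies $\|Z_x-Z_y\|_{\psi_2}\le K_0\|x-y\|$. By generic chaining and the majorizing measure theorem \cite[Theorems 8.5.5 and 8.6.1]{Ver}, its oscillation is at most $CK_0(w(T)+u\operatorname{diam}(T))$ with probability at least $1-2e^{-u^2}$.

Write $\X=\Sigma^{1/2}W$ with $W$ isotropic in the range of $\Sigma$, and let $\zeta=(Y-\X^\top\bb_0)/\sigma$. The vector $(W,\zeta)$ is isotropic, and by \eqref{eq:sg} its sub-Gaussian norm is at most $\kappa$. Let the rows of $M$ be the $n$ observed copies of this vector. Then $\sqrt n\,G(\bb)=Z_x$ at $x=(\Sigma^{1/2}(\bb_0-\bb),\sigma)$, and the lemma follows.
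\end{proof}

\begin{lemma}\label{lem:phi}
Let $\phi(r)=\sqrt{\sigma^2+r^2}-\sigma$. Let $0<\eta\le1/4$ and $s\ge8\eta\sigma$. For all $r\ge0$ and $0\le r_1\le s$,
\[
\phi(r)-\eta r\ge\tfrac12\phi(r)-\tfrac12\phi(s),\qquad\phi(r_1)+\eta r_1\le\tfrac32\phi(s).
\]
\end{lemma}

\begin{proof}
We have $\phi(r)\ge r^2/(2\sigma+r)$, and this is at least $2\eta r$ when $r\ge s$. Hence $\eta r\le\frac12\max\{\phi(r),\phi(s)\}$ for every $r\ge0$. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:select}
Assume \eqref{eq:sg}. Let $\bb_1,\dots,\bb_m$ be fixed vectors, and let $\widetilde\bb$ minimize $L_n$ among them. If $\log(2m/\alpha)\le cn$, then with probability at least $1-\alpha$,
\[
\|\widetilde\bb-\bb_0\|_\Sigma\le4\min_i\|\bb_i-\bb_0\|_\Sigma+C\sigma\sqrt{\log(2m/\alpha)/n}.
\]
The constants depend only on $\kappa$.
\end{lemma}

\begin{proof}
Let $r_i=\|\bb_i-\bb_0\|_\Sigma$, with $r_1$ the smallest, and let $\eta=C\sqrt{\log(2m/\alpha)/n}\le1/4$. Apply Lemma \ref{lem:dev} to each pair $\{\bb_0,\bb_i\}$. With probability at least $1-\alpha$, we get $|G(\bb_i)-G(\bb_0)|\le\eta r_i$ for all $i$. On this event, $r=\|\widetilde\bb-\bb_0\|_\Sigma$ satisfies $\phi(r)-\eta r\le\phi(r_1)+\eta r_1$. Lemma \ref{lem:phi} with $s=r_1+8\eta\sigma$ gives $\phi(r)\le4\phi(s)$, and so $r\le4s$.
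\end{proof}

\begin{lemma}\label{lem:tree}
Let $J\ge2$ be an integer and let $k=J4^J$. Consider a rooted tree of depth $J$ in which each node at depth $i-1$ has $2^{J4^i}$ children. Attach orthonormal vectors $e_u$ to the nodes other than the root. For a leaf $v$ whose path from the root is $v_1,\dots,v_J=v$, put
\[
x_v=\sum_{i=1}^J2^{J-i}e_{v_i},
\]
and let $T$ be the convex hull of the points $\pm x_v$. The tree has between $2^k$ and $e^{Ck}$ nodes, and all the $x_v$ have the same norm $\Lambda\le2^J$. Moreover:
\begin{itemize}
\item[(i)] $T$ is covered by $e^{Ck}$ balls of radius $C$;
\item[(ii)] $w(T\cap B)\ge cJ\sqrt k$.
\end{itemize}
\end{lemma}

\begin{proof}
The number of nodes at depth $i$ lies between $2^{J4^i}$ and $2^{2J4^i}$, and $\Lambda^2=(4^J-1)/3$. This gives the first two statements.

(i) Every point of $T$ is a difference of two points of the form $z=\sum_v\lambda_vx_v$, with $\lambda_v\ge0$ and $\sum_v\lambda_v\le1$. It suffices to cover the set of such $z$. For a node $u$ at depth $i(u)$, let $f(u)$ be the total weight of the leaves below it, so that $z_u=2^{J-i(u)}f(u)$. Call $u$ \emph{heavy} if $f(u)\ge4^{i(u)-J}$, and \emph{light} otherwise.

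Along a path from the root, $f$ does not increase while the threshold does. So the heavy nodes on the path to a leaf $v$ are the first $m(v)$ nodes, for some $m(v)\ge0$. For $i>m(v)$ we have $f(v_i)<4^{m(v)+1-J}$, and therefore
\[
\sum_{u\text{ light}}z_u^2=\sum_v\lambda_v\sum_{i>m(v)}4^{J-i}f(v_i)\le\sum_v\lambda_v\sum_{i>m(v)}4^{m(v)+1-i}\le\frac43.
\]
For $i\le m(v)$ we have $f(v_i)\ge4^{m(v)-J}$, and therefore
\begin{equation}\label{eq:heavy}
\sum_{u\text{ heavy}}4^{i(u)-J}=\sum_v\lambda_v\sum_{i\le m(v)}\frac{4^{i-J}}{f(v_i)}\le\sum_v\lambda_v\sum_{i\le m(v)}4^{i-m(v)}\le\frac43.
\end{equation}
In particular, there are at most $4^J$ heavy nodes.

Set the light coordinates of $z$ to zero, and round the heavy ones to multiples of $2^{-J}$. This moves $z$ by at most $3$. A heavy node at depth $i$, together with its rounded coordinate, can be described by a prefix-free word of at most $CJ4^i$ bits. By \eqref{eq:heavy}, the rounded vector is described by at most $Ck$ bits in total. So there are at most $e^{Ck}$ rounded vectors.

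(ii) Fix $4^J$ distinct nodes at depth $1$. From each of them, descend to a leaf by always moving to the child $u$ with the largest value of $\ip g{e_u}$. The values at the children of a node are independent of the choices that led to it. The expected maximum of $M\ge2$ independent standard Gaussians is at least $c\sqrt{\log M}$. Hence each depth $i\ge2$ contributes at least
\[
2^{J-i}\,c\sqrt{J4^i}=c\sqrt k
\]
to the expectation of $\ip g{x_v}$, while depth $1$ contributes zero. Let $h$ be the average of the $4^J$ resulting vectors $x_v$. These vectors are orthogonal, so $\|h\|^2=4^{-J}\Lambda^2\le1$. Thus $h\in T\cap B$ and $\E\ip gh\ge c(J-1)\sqrt k$.
\end{proof}

\end{document}
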